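\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\ul}{\mathrm{ul}}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{\bf Type II blow-up for the cubic Complex Ginzburg-Landau equation in three dimensions}
\author{Claude}
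\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cubic Complex Ginzburg-Landau equation in $\R^3$ is subcritical in the sense of Sobolev. We prove that it nevertheless has solutions which blow up faster than the self-similar rate $(T-t)^{-1/2}$. For an unbounded open set of coefficients, and for $\alpha$ in a dense subset of an interval $(\frac12,\alpha_0)$, we construct smooth compactly supported data whose solution blows up at a single point, with $\|u(t)\|_{L^\infty}\sim c\,(T-t)^{-\alpha}$. We also determine the profile. It is an entire solution of the equation in the plane, describing a vortex ring whose collapse is arrested, and its time variable plays the role of the third space variable.
\end{abstract}

\section{Introduction}

This paper is about the blow-up rate for the Complex Ginzburg-Landau (CGL) equation
\begin{equation}\label{GL}
u_t=(1+i\beta)\Delta u+(1+i\delta)|u|^{p-1}u,\qquad u(\cdot,0)=u_0\in L^\infty(\R^N,\C),
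\end{equation}
where $\beta,\delta\in\R$ and $p>1$. Our results concern the cubic case $p=3$. It arises as the amplitude equation of a subcritical oscillatory instability, for instance in plane Poiseuille flow (see Stewartson and Stuart \cite{SS}, Hocking and Stewartson \cite{HS}, and the survey \cite{AK}).

The Cauchy problem is locally well posed in $L^\infty$. If the maximal time of existence $T$ is finite, then $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$. A point is a blow-up point if $u$ is unbounded in each of its neighborhoods.

\begin{definition}
The blow-up is of \emph{type I} if $(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}$ stays bounded as $t\to T$, and of \emph{type II} otherwise.
\end{definition}

For real solutions of the nonlinear heat equation ($\beta=\delta=0$), the Sobolev exponent is the dividing line. If $(N-2)p<N+2$, every blow-up is of type I, by Giga and Kohn \cite{GK} and Giga, Matsui and Sasayama \cite{GMS}. This estimate is the starting point of the classification of blow-up profiles. Type II blow-up does occur for some critical and supercritical exponents; see for example \cite{HV,Sch,CMR,dPMWZ}.

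For $\beta\ne\delta$, the energy behind the type I estimate is lost, and most of what is known comes from constructions. These depend on the sign of $p-\delta^2-\beta\delta(p+1)$.
\begin{itemize}
\item When it is positive, stable blow-up solutions were obtained by Zaag \cite{Z}, Masmoudi and Zaag \cite{MaZ}, and Chen, Hou, Nguyen and Wang \cite{CHNW}.
\item When it vanishes, Nouaili and Zaag \cite{NZ} (for $\beta=0$) and Duong, Nouaili and Zaag \cite{DNZ1} found a profile with a different logarithmic correction.
\item When it is negative, flat profiles were constructed in \cite{DNZ2} for $\beta=0$. In part of this range, formal and numerical work predicts that dispersion arrests the collapse (Popp, Stiller, Kuznetsov and Kramer \cite{PSKK}).
\end{itemize}
For the version of CGL in which the nonlinearity does not increase $|u|$, self-similar singularities are studied in \cite{PS,BRW,DF,DS}. All the singularities just mentioned are of type I, and the blow-up estimates that Nouaili and Zaag \cite{NZ10} derive from their Liouville theorem take a type I bound as a hypothesis. To our knowledge, it was not known whether this bound holds for all solutions of \eqref{GL} when $p$ is Sobolev subcritical.

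\medskip

We show that it does not, even for $p=3$ and $N=3$. Let
\[
\Sigma=\Big\{(\beta,\delta)\ :\ 2\beta+K<\delta<\Big(2+\frac1K\Big)\beta\Big\},
\]
where $K$ is a large absolute constant, fixed in Appendix \ref{apppulse}. This set is open and unbounded, and it lies in the third range above.

\begin{theorem}[Type II blow-up]\label{th1}
Let $p=3$, $N\ge3$ and $(\beta,\delta)\in\Sigma$. There are $\alpha_0>\frac12$ and a dense subset $\mathcal A$ of $(\frac12,\alpha_0)$ with the following property. For each $\alpha\in\mathcal A$, there is $u_0\in C_c^\infty(\R^N,\C)$ such that the solution of \eqref{GL} blows up in finite time $T$, and the origin is its only blow-up point. Moreover, with $P$ and $\varpi$ given by Theorem \ref{th2} below:

(i) (Rate)
\[
\lim_{t\to T}\,(T-t)^{\alpha}\|u(t)\|_{L^\infty}=\|P\|_{L^\infty(\R^2\times\R)}\in(0,\infty).
\]

(ii) (Profile) There is an integer $j$ such that, if $z\in\R^{N-2}$ satisfies $\beta^{-j}|z|^{2j}=(T-t)+\tau(T-t)^{2\alpha}$, then
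\[
(T-t)^{\alpha(1+2i\varpi)}\,u\big((T-t)^\alpha y,z,t\big)\to P(y,\tau)\quad\mbox{as }t\to T,
\]
locally uniformly in $(y,\tau)\in\R^2\times\R$.
\end{theorem}

The profile $P$ comes from our second result, which is a rigorous instance of arrested collapse.

\begin{theorem}[A peaking solution in the plane]\label{th2}
Let $p=3$ and $(\beta,\delta)\in\Sigma$. For every large integer $m$, equation \eqref{GL} has a smooth solution $P$ on $\R^2\times\R$, equal to $e^{im\arg x}$ times a radial function, such that
\[
|P(x,t)|\le\frac{C}{1+|x|+|t|^{1/2}},\qquad
\lim_{t\to-\infty}\big\||t|^{\frac12+i\varpi}P(|t|^{\frac12}\,\cdot\,,t)-\Phi\big\|_{L^\infty}=0,
\]
for some $\varpi\in\R$ and $\Phi\not\equiv0$.
\end{theorem}

\begin{rem}
The function $A(x,t)=|t|^{-\frac12-i\varpi}\Phi(x/|t|^{\frac12})$, $t<0$, is a self-similar solution which blows up at $t=0$. The rescaled solutions
\begin{equation}\label{Plambda}
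P_\lambda(x,t)=\lambda^{-1-2i\varpi}P(x/\lambda,t/\lambda^2)
\end{equation}
converge uniformly to $A$ at time $-1$ as $\lambda\to0$. They follow $A$ up to the height $\lambda^{-1}$ and then decay. So the collapse can be arrested at an arbitrarily large amplitude, and a limit of global solutions can blow up. We borrow the word ``peaking'' from the Sobolev supercritical heat equation (see Galaktionov and V\'azquez \cite{GV}).
\end{rem}

\begin{rem}
For $N=3$, the solution of Theorem \ref{th1} is largest on two rings of radius about $(T-t)^\alpha$. They travel along the axis, at distance about $(T-t)^{1/2j}$ from the origin, and collide at time $T$. In the type II constructions quoted above, the solution concentrates a steady state. No steady state is concentrated here.
\end{rem}

\begin{rem}
The coefficients in $\Sigma$ are large, so \eqref{GL} is close to the focusing Schr\"odinger equation, which has fast ring singularities \cite{FG,MRS14}. Theorem \ref{th1} is not a perturbation of these: the dissipation is fixed and scale invariant, so it is felt at all scales. See \cite{FL} for its effect on critical collapse.
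\end{rem}

\begin{rem}
The data are tuned along finitely many unstable directions, and we make no claim of stability. The number $\alpha_0$ given by the proof is not optimal. We do not decide whether type II blow-up occurs for $N\le2$.
\end{rem}

Let us describe the proof. For large $m$, the cross-section of a vortex ring in the plane is the explicit pulse of Hocking and Stewartson \cite{HS} and Pereira and Stenflo \cite{PeS}. In $\Sigma$, two things happen together: the ring shrinks, and one branch of its unstable manifold enters the region where a sharp Gagliardo-Nirenberg inequality makes the mass decrease. This gives Theorem \ref{th2}. We then let the size and the peaking time of $P$ depend on $z$, so that the slices close to $z=0$ peak very high, and relatively long before $T$.

Adding a variable to a lower dimensional singularity is an idea we take from Merle, Rapha\"el and Szeftel \cite{MRS} and Collot, Merle and Rapha\"el \cite{CMR}. In those works the type of the blow-up is preserved, whereas here type II is produced from type I. Expansions about a prescribed blow-up surface go back to Kichenassamy and Littman \cite{KL}. Near the origin, we control finitely many expanding modes through the initial data, as in Bricmont and Kupiainen \cite{BK}, Merle and Zaag \cite{MeZ} and \cite{NZ}. We couple this with an outer estimate, in the spirit of inner--outer gluing (see for instance \cite{dPMWZ}).

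\medskip

Section \ref{secformal} explains the construction formally, and Section \ref{secform} sets up the problem. Theorem \ref{th2} is proved in Section \ref{secP}, and the blow-up solution is built in Section \ref{secU}. In both sections the main argument comes before the technical results. Section \ref{secend} completes the proof of Theorem \ref{th1}. Two appendices treat the pulse and the linearization around $A$.

\section{Formal approach}\label{secformal}

From now on $p=3$. After replacing $u(X,t)$ by $\delta^{1/2}u(\beta^{1/2}X,t)$, the equation reads
\begin{equation}\label{eq}
u_t=d\Delta u+f(u),\qquad f(u)=g|u|^2u,\qquad d=\e+i,\quad g=\kappa\e+i,
\end{equation}
with $\e=1/\beta$ and $\kappa=\beta/\delta$. We work with \eqref{eq} throughout. In $\Sigma$,
\begin{equation}\label{range}
0<\e\le K^{-2},\qquad K\e/3\le1-2\kappa\le1/K .
\end{equation}
Apart from the classical inequality \eqref{GN}, nothing else in this section is used in the proofs.

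\subsection{A vortex ring in the plane}
A ring of radius $R$, width $R/m$ and winding number $m\gg1$ obeys, at main order, the one dimensional equation $w_\tau=d(w''-w)+f(w)$. This equation has a pulse $e^{i\omega\tau}Q$. At the next order, curvature pulls the ring inwards and the centrifugal term pushes it outwards. For small $\e$, curvature wins when $\kappa<\frac12$. The speed is proportional to $1/R$, so the collapse is self-similar.

On the other hand, $\frac12\frac{d}{d\tau}\|w\|_{L^2}^2=-\e(\|w\|_{H^1}^2-\kappa\|w\|_{L^4}^4)$, and the sharp Gagliardo-Nirenberg inequality on $\R$ (see \cite{Na}) gives
\begin{equation}\label{GN}
\|w\|_{L^4}^4\le\frac1{\sqrt3}\|w\|_{L^2}^3\|w'\|_{L^2}\le\frac{1}{2\sqrt3}\|w\|_{L^2}^2\|w\|_{H^1}^2 .
\end{equation}
So solutions with $\kappa\|w\|_{L^2}^2<2\sqrt3$ decay. It turns out that $\kappa\|Q\|^2_{L^2}\to2\sqrt3$ as $(\e,\kappa)\to(0,\frac12)$. Thus, for $\kappa$ slightly below $\frac12$, the ring collapses, and yet a small loss of mass destroys it.

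\subsection{Adding a variable}
Write $X=(x,z)\in\R^2\times\R^{N-2}$ and take $0$ as the blow-up time. We will have $P_\lambda=A+\lambda^{2\mu}\Psi_1+\lambda^{4\mu}\Psi_2+\dots$ for $t\ll-\lambda^2$, where $\mu$ is an unstable eigenvalue. Consider
\begin{equation}\label{Psharp}
P^\sharp(x,z,t)=P_{|z|^q}\big(x,\,t+|z|^{2j}\big),\qquad q=k/\mu,
\end{equation}
where $j$ and $k$ are integers, so that $P^\sharp$ is smooth across $z=0$ for $t<0$. The slice at height $z$ peaks at time $-|z|^{2j}$ with amplitude $|z|^{-q}$. If $q>j$, this gives $\|P^\sharp(t)\|_{L^\infty}\approx|t|^{-q/2j}$, which is a type II rate.

The error in \eqref{eq} is $-d\Delta_zP^\sharp$. At the peak its relative size is $|z|^{4j-2-2q}$, a large power of $|z|$ when $j$ is large and $q/j$ is close to $1$. Errors made long before the peak are strongly amplified by the instabilities of $A$, and we remove them to high order. The remaining ones are amplified by at most $|z|^{-C(q-j+1)}$, which we can afford.

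\section{Formulation of the problem}\label{secform}

We view $\C$ as a real vector space, with $\la u,v\ra=\Re\int u\bar v$ and $f'(U)v=g(2|U|^2v+U^2\bar v)$. \emph{Interior regularity} refers to the standard estimates for the parabolic system $\pa_t-d\Delta$ on backward cylinders $\{|X-X_1|\le R,\ t_1-R^2\le t\le t_1\}$. We fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Ring variables in the plane}
Let $h=1/m$ and $c\ge0$. We write
\begin{equation}\label{ring}
u(x,t)=\frac mR\,e^{im\arg x}\,w(\xi,\tau),\qquad \xi=m\log\frac{|x|}R,\qquad \frac{dR}{d\tau}=-chR,\qquad\frac{dt}{d\tau}=h^2R^2 .
\end{equation}
For $x\neq0$, equation \eqref{eq} becomes
\begin{equation}\label{eqw}
e^{2h\xi}\big(w_\tau+c(w'+hw)\big)=d(w''-w)+e^{2h\xi}f(w),
\end{equation}
where $'=\pa_\xi$. The measure $|u|^2dx$ corresponds to a constant multiple of $|e^{h\xi}w|^2d\xi$. We set
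\[
\|v\|_{\ul}=\sup_{\xi_0}\|v\|_{L^2(\xi_0,\xi_0+1)},\qquad [w]=\|e^{h\xi}w\|_{\ul}.
\]
The next result, proved in Appendix \ref{apppulse}, describes the limit $h=c=0$.

\begin{prop}[The pulse]\label{pulse}
Let $(\beta,\delta)\in\Sigma$. There are $\omega\in\R$ and an even function $Q$, decaying exponentially with its derivatives, which is a zero of $\Fc(w)=d(w''-w)+f(w)-i\omega w$. The operator $L=\Fc'(Q):H^1(\R)\to H^{-1}(\R)$ has the following properties.

(i) $\ker L=\mathrm{span}\{iQ,Q'\}$ and $H^{-1}=\ker L\oplus\mathrm{ran}\,L$.

(ii) $L$ has an algebraically simple eigenvalue $\mu_*>0$, and $\lambda-L$ is invertible for all real $\lambda>\mu_*$.

(iii) There is $c_*>0$ such that $c_*Q'+2d\xi(Q''-Q)\in\mathrm{ran}\,L$.

(iv) There are $a_0>0$ and a series $w^*(a)=\sum_{k\ge0}a^kw^*_k$ in the real variable $a$, with $w_0^*=Q$ and $w_1^*\neq0$, such that
\[
\sum_k a_0^k\|w_k^*\|_{H^1}<\infty,\qquad \mu_*a\pa_aw^*=\Fc(w^*),\qquad\kappa\|w^*(a_0)\|_{L^2}^2<2\sqrt3 .
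\]
\end{prop}

\subsection{The peaking solution}
Theorem \ref{th2} is contained in the following statement, proved in Section \ref{secP}.

\begin{prop}\label{propP}
Let $(\beta,\delta)\in\Sigma$ and let $m$ be large. There are $\varpi\in\R$, $\mu\ge1$, $t_1<0$ and a smooth solution $P$ of \eqref{eq} on $\R^2\times\R$, equal to $e^{im\arg x}$ times a radial function, such that
\begin{equation}\label{Pbound}
|\pa_t^i\nabla^nP|\le C_{i,n}\,(1+|x|+|t|^{1/2})^{-1-2i-n}\qquad(i,n\ge0),
\end{equation}
and, for $t\le t_1$,
\begin{equation}\label{Pseries}
P=\sum_{l\ge0}\Psi_l,\qquad\Psi_l(x,t)=|t|^{-\frac12-i\varpi-l\mu}\,\Phi_l\big(x/|t|^{\frac12}\big),\qquad\sum_l|t_1|^{-l\mu}\|\Phi_l\|_{L^\infty}<\infty .
\end{equation}
The function $\Phi=\Phi_0$ tends to $0$ at infinity and is not identically zero.
\end{prop}

Put $A=\Psi_0$ and $\Pc(x,t,b)=\sum b^l\Psi_l(x,t)$. Then $P_\lambda=\Pc(\cdot,\cdot,\lambda^{2\mu})$ for $t\le t_1\lambda^2$, so $\Pc$ solves \eqref{eq} identically in the real parameter $b$. Differentiating this equation in $b$ and using interior regularity, we get by induction
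\begin{equation}\label{Pcal}
|\pa_b^l\pa_t^i\nabla^n\Pc|\le C_{l,i,n}|t|^{-\frac12-l\mu-i-\frac n2}\qquad\mbox{when $|b||t|^{-\mu}$ is small.}
\end{equation}

We also need to invert the linearization around $A$. We regard $A$ as a function on $\R^n\times(-\infty,0)$, $n\in\{2,N\}$, which does not depend on $z$. The next lemma is proved in Appendix \ref{applin}.

\begin{lemma}[Linearization around $A$]\label{dich}
There is $C_n\ge0$, with $C_2=0$, such that the following holds for each $e_2\ge0$, each $t_*<0$, and all $e_1>C_n$ outside a countable set depending on $e_2$. Let $F$ be continuous on $\R^n\times[t_*,0)$, with
\[
|F|\le|t|^{-\frac32-e_1}(|t|+|X|^2)^{e_2},
\]
and $F=o(|X|^{2e_2})$ as $|X|\to\infty$, locally uniformly in $t$. Then $(\pa_t-d\Delta-f'(A))v=F$ has a solution, depending linearly on $F$, with $|v|\le C|t|^{-\frac12-e_1}(|t|+|X|^2)^{e_2}$.
\end{lemma}

\subsection{Scales and weights in $\R^N$}\label{secweights}
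We choose the parameters in the following order.
\begin{itemize}
\item We fix $m$ and $P$, and put $C_P=2C_{0,0}$, with $C_{0,0}$ from \eqref{Pbound}.
\item We take $\Lambda\ge C_N+2$, large in terms of $\e,\kappa,N,C_P$ (see Lemma \ref{outer}), and we set
\[
\alpha_0=\tfrac12+\tfrac1{16\Lambda},\qquad\mathcal A=\{\alpha\in(\tfrac12,\alpha_0):\ \mu\alpha\in\mathbb Q\}.
\]
\item Given $\alpha\in\mathcal A$, we take an integer $j\ge8\Lambda+10$ such that $k=2j\mu\alpha$ is an integer. With $q=k/\mu=2j\alpha$ and $J=j-1$, we have
\begin{equation}\label{param}
q>j,\qquad 3q\le4j-2,\qquad J-3-4\Lambda(q-J)\ge1 .
\end{equation}
\item We take $M\in[2J\Lambda-3,\,2J\Lambda-2]$ such that Lemma \ref{dich} applies with $n=N$ and
\begin{equation}\label{e12}
e_2=J\Lambda-2,\qquad e_1=e_2+\Lambda-\tfrac{M+1}2\in[\Lambda-\tfrac32,\Lambda-1].
\end{equation}
\item Finally, the initial time $t_0<0$ is taken close to $0$.
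\end{itemize}
Here and in Sections \ref{secU} and \ref{secend}, constants may depend on all these parameters except $t_0$. Until the end of Section \ref{secU}, $o(1)$ tends to $0$ as $t_0\to0$, uniformly on $\R^N\times[2t_0,0)$.

Let $r=\min(|X|,1)$, $\rho=(|t|+r^2)^{1/2}$ and $\sigma=-t-\min(|z|,1)^{2j}$. So $\sigma$ is the time left before the slice at height $z$ peaks. We define two local length scales by
\[
\ell_0^2=|\sigma|+r^{2q},\qquad \ell^{-2}=\ell_0^{-2}+|t_0|^{-1}.
\]
Since $\ell/\ell_0\le\min(1,|t_0|^{1/2}r^{-q})$, we have
\begin{equation}\label{small}
\rho\,\ell/\ell_0=o(1).
\end{equation}

\begin{definition}[The weight]
We set $W=\rho^M\Gamma^\Lambda$, where
\[
\Gamma=e^{t/|t_0|}\,\ell_0^{-2}\ \mbox{ if }\sigma\ge0,\qquad\Gamma=e^{t/|t_0|}\,\ell_0^{2}\,r^{-4q}\ \mbox{ if }\sigma\le0 .
\]
\end{definition}
The function $\Gamma$ is locally Lipschitz for $t<0$, and $\pa_t\log\Gamma=\ell^{-2}$. We use two overlapping regions.

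In the \emph{early region} $|t|\ge r^{2J}/2$, we have $\sigma>0$, $\ell_0^2=(1+o(1))|t|$ and $\rho^{2J}\ls|t|$. Hence
\begin{equation}\label{Wearly}
W\approx\rho^M|t|^{-\Lambda},\qquad \ell_0W\ls\rho^{J-3}.
\end{equation}
In the \emph{late region} $|t|\le r^{2J}$, we have $\rho\approx r$, $r^q\le\ell_0\ls r^J$ and $r^{-2J}\ls\Gamma\ls r^{2J-4q}$. Hence
\begin{equation}\label{Wlate}
W\gtrsim r^{-2},\qquad\ell_0W\ls r^{J-3-4\Lambda(q-J)}.
\end{equation}
By \eqref{param} and \eqref{small}, we have everywhere
\begin{equation}\label{Wsmall}
\ell_0W\ls\rho,\qquad \ell\, W=o(1).
\end{equation}

\section{Existence of the peaking solution}\label{secP}

In this section $(\beta,\delta)\in\Sigma$ is fixed, and $k$ is a running index.

\subsection{Proof of Proposition \ref{propP} assuming technical results}

\begin{prop}[The shrinking ring and an unstable curve]\label{propring}
For small $h>0$ there are $c_h,\omega_h,\mu_h$ and a series $w(a)=\sum a^kw_k$, with $\sum a_0^k(\|w_k\|_{H^1}+[w_k])<\infty$, such that $e^{i\omega_h\tau}w(e^{\mu_h\tau})$ solves \eqref{eqw} with $c=hc_h$ as long as $e^{\mu_h\tau}\le a_0$. As $h\to0$,
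\[
(c_h,\omega_h,\mu_h)\to(c_*,\omega,\mu_*),\qquad\|w_0-Q\|_{H^1}\to0,\qquad\|e^{h\xi}w(a_0)-w^*(a_0)\|_\ul\to0 .
\]
\end{prop}

For $\theta>0$, a weight $\psi(\xi)>0$ and $v=e^{h\xi}w$, we define
\[
I_\psi=\int|v|^2\psi,\qquad D_\psi=\int(|w'|^2+|w|^2)\psi,\qquad\mathcal M=\sup_{\xi_0}\int|v|^2e^{-\theta|\xi-\xi_0|}d\xi .
\]

\begin{lemma}[Local form of \eqref{GN}]\label{locGN}
For every $\vartheta>0$ there is $\theta_0>0$ such that, if $0<h\le\theta\le\theta_0$ and $|\psi'|\le\theta\psi$, then
$\int|v|^2|w|^2\psi\le\frac{1+\vartheta}{2\sqrt3}\,\mathcal M\,D_\psi$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{propP}]
\emph{Step 1: the solution for $t\le t_1$.} We insert the solution of Proposition \ref{propring} in \eqref{ring}, with $R=e^{-h^2c_h\tau}$ and $t=-R^2/(2c_h)$. Let $t_1$ be the time at which $e^{\mu_h\tau}=a_0$. We obtain a function $P$ of the form \eqref{Pseries}, with
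\[
\varpi=\frac{\omega_h}{2h^2c_h},\qquad\mu=\frac{\mu_h}{2h^2c_h}\ge1 .
\]
The claims on $\Phi$ hold because $0\ne w_0\in H^1$. Since $w\in H^1$, $P(t)$ is bounded and $\nabla P(t)\in L^2(\R^2)$. A point has zero capacity in the plane, so $P$ is a weak solution across $x=0$. It is therefore smooth, with bounded derivatives. We extend $P$ as the maximal $L^\infty$ solution, on $(-\infty,T_P)$. It keeps its symmetry, by uniqueness. As $m\ge2$, both $P$ and $\nabla P$ vanish at $x=0$.

\emph{Step 2: the local masses decrease for $t\ge t_1$.} We now use \eqref{ring} with $c=0$ and $R$ frozen at its value at $t_1$. By Proposition \ref{pulse}(iv), we can choose $\vartheta\in(0,1)$, then $\theta\le\min(\theta_0,\e\vartheta)$, such that for all small $h\le\theta/4$ the inequality
\begin{equation}\label{below}
(1+\vartheta)\kappa\,\mathcal M<2\sqrt3\,(1-2\vartheta)
\end{equation}
holds at time $t_1$. Consider the weights
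\[
\psi=e^{-\theta|\xi-\xi_0|}\qquad\mbox{and}\qquad\psi=e^{-2h\xi}\min\big(1,e^{-\theta(\xi-\xi_0)/2}\big).
\]
They satisfy $|\psi'|\le\theta\psi$, and the integrals below converge by Step 1. From \eqref{eqw},
\[
\tfrac12\tfrac{d}{d\tau}I_\psi=-\e D_\psi-\Re\Big(d\int w'\bar w\psi'\Big)+\kappa\e\int|v|^2|w|^2\psi ,
\]
and the middle term is at most $\theta D_\psi$. In particular $\frac{d}{d\tau}I_\psi\le2\kappa\e\|w\|_{L^\infty}^2I_\psi$, so $\mathcal M$ stays finite and cannot jump upwards. As long as \eqref{below} holds, Lemma \ref{locGN} gives
\begin{equation}\label{mono}
\tfrac12\tfrac{d}{d\tau}I_\psi\le-\e\vartheta D_\psi ,
\end{equation}
so $\mathcal M$ does not increase. Hence \eqref{below} and \eqref{mono} hold up to $T_P$.

From now on $m$ is fixed. The bound on $\mathcal M$ for $t\ge t_1$ and the bound on $[w]$ for $t\le t_1$ give
\begin{equation}\label{annuli}
\int_{R<|x|<2R}|P(x,t)|^2dx\le C\qquad\mbox{for all }R>0,\ t<T_P .
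\end{equation}
Let $H_n(t)=\int|P|^2|x|^{-n}dx$. Integrating \eqref{mono} for the second weight and letting $\xi_0\to\infty$, we get $H_2(t')+C^{-1}\int_t^{t'}H_4\le H_2(t)$ for $t_1\le t\le t'<T_P$. By \eqref{annuli}, $H_2\le R^2H_4+CR^{-2}$ for all $R$, so $H_2^2\le CH_4$. For $t\le t_1$, we have $H_2=C|t|^{-1}\|w\|_{L^2}^2$. Altogether,
\begin{equation}\label{H2}
H_2(t)\le C/(1+|t|)\qquad\mbox{for all }t<T_P.
\end{equation}

\emph{Step 3: the pointwise bound.} Fix $n\ge1$ and $t'<T_P$, and let $\mathfrak d=1+\min(|x|,n)+|t|^{1/2}$. The supremum $S$ of $\mathfrak d|P|$ over $t\le t'$ is finite. Suppose $S\ge8$, pick a point $(x_2,t_2)$ where $\mathfrak d|P|\ge S/2$, and let $B=|P(x_2,t_2)|$. On the backward cylinder of radius $1/B$ at this point, $\mathfrak d\ge\mathfrak d(x_2,t_2)/2$, so $|P|\le4B$.

By interior regularity and symmetry, $|P(\cdot,t_2)|\ge B/2$ where $\big||x|-|x_2|\big|\le c_0/B$, with $c_0=c_0(\e,\kappa)>0$. As $P(0,t_2)=0$, this forces $|x_2|\ge c_0/B$. Then \eqref{annuli} gives $B|x_2|\le C$. Also $H_2(t_2)\gtrsim B/|x_2|\gtrsim B^2$, so \eqref{H2} gives $B^2(1+|t_2|)\le C$. Thus $S\le C$, independently of $n$ and $t'$.

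It follows that $T_P=\infty$ and that \eqref{Pbound} holds for $i=n=0$. Interior regularity on cylinders of radius $(1+|x|+|t|^{1/2})/4$ gives the other cases.
\end{proof}

\subsection{Proof of the technical results}

\begin{proof}[Proof of Lemma \ref{locGN}]
Let $\nu>0$ be small. Take $\varrho\in C_c^\infty(\R,[0,1])$, $\varrho\not\equiv 0$, with $\int\varrho^2\le(1+\nu)\int\varrho^4$ and $\int\varrho'^2\le\nu\int\varrho^2$. Put $\varrho_y=\varrho(\cdot-y)$ and $\phi=\psi^{1/2}w$. If $\theta_0$ is small, the ratio $|v|^2/|\phi|^2=e^{2h\xi}/\psi$ varies by a factor at most $1+\nu$ on the support of $\varrho_y$, and $\|\varrho_yv\|^2_{L^2}\le(1+\nu)\mathcal M$. So \eqref{GN}, applied to $\varrho_y\phi$, gives
\[
\int\varrho_y^4|v|^2|\phi|^2\le\frac{(1+\nu)^2}{2\sqrt3}\,\mathcal M\,\|\varrho_y\phi\|_{H^1}^2 .
\]
We integrate in $y$. Since $\int\|\varrho_y\phi\|^2_{H^1}dy\le(1+\nu)\|\varrho\|_{L^2}^2\|\phi\|_{H^1}^2$ and $\|\phi\|_{H^1}^2\le(1+\theta)D_\psi$, the lemma follows.
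\end{proof}

For $h,c\ge0$ and $\Re\lambda\ge0$, let
\[
T_{h,c,\lambda}w=-d(w''-w)+e^{2h\xi}\big(\lambda w+c(w'+hw)\big).
\]

\begin{lemma}[The free operator]\label{free}
For $F\in H^{-1}$, the equation $T_{h,c,\lambda}w=F$ has a unique solution $w=S_{h,c,\lambda}F$ in $H^1$, and
\begin{equation}\label{freeest}
\|w\|_{H^1}^2+\Re\lambda\,\|e^{h\xi}w\|_{L^2}^2+c\,[w]^2\le C(\e)\|F\|_{H^{-1}}^2 .
\end{equation}
Moreover:

(a) If $(h,c,\lambda)$ converges and $F$ converges weakly, then $w$ converges weakly in $H^1$ to the solution of the limit equation.

(b) As $(h,c,\lambda)\to(0,0,\lambda_0)$, $\mathcal CS_{h,c,\lambda}\to\mathcal CS_{0,0,\lambda_0}$ in operator norm, for every compact operator $\mathcal C$ defined on $H^1$. This applies to $f'(Q):H^1\to H^{-1}$.

(c) If $(h,c,\lambda)\to(0,0,\lambda_0)$ with $\Re\lambda_0>0$, and $F\to F_0$ in $H^{-1}$, then $w\to S_{0,0,\lambda_0}F_0$ in $H^1$ and $e^{h\xi}w\to S_{0,0,\lambda_0}F_0$ in $L^2$.
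\end{lemma}

\begin{proof}
Let $w\in H^1$ be a solution and $v=e^{h\xi}w$. Test the equation with $\psi w$, where $\psi=1$ for $\xi\le\xi_0$, $\psi=0$ for $\xi\ge\xi_0+1$, and $\psi$ is affine in between. Since $e^{2h\xi}\Re(\bar w(w'+hw))=\frac12(|v|^2)'$, we get
\[
\e D_\psi+\Re\lambda\,I_\psi+\frac c2\int_{\xi_0}^{\xi_0+1}|v|^2=\la F,\psi w\ra+\Re\Big(d\int_{\xi_0}^{\xi_0+1}w'\bar w\Big).
\]
Letting $\xi_0\to\infty$ yields
\begin{equation}\label{energy}
\e\|w\|_{H^1}^2+\Re\lambda\,\|v\|_{L^2}^2\le\la F,w\ra,
\end{equation}
with equality if $c=0$. Returning to a finite $\xi_0$, we bound $c[w]^2$. This proves \eqref{freeest} and uniqueness. For existence, solve in $H_0^1(-n,n)$ by the Lax-Milgram lemma and let $n\to\infty$.

Item (a) follows from \eqref{freeest} and uniqueness, and (b) follows from (a). In (c), we have weak convergence of $w$ and $v$, and \eqref{energy} is an equality in the limit. So the norms converge.
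\end{proof}

Cutting $\R$ into unit intervals $I$, and using the Sobolev embedding on each of them, we find
\begin{equation}\label{tri}
\|v_1v_2w\|_{H^{-1}}\ls\|v_1\|_\ul\|v_2\|_\ul\Big(\sum_I\|w\|^2_{L^\infty(I)}\Big)^{1/2}\ls\|v_1\|_\ul\|v_2\|_\ul\|w\|_{H^1}.
\end{equation}
Thus $\|e^{2h\xi}w_1w_2w_3\|_{H^{-1}}\ls[w_1][w_2]\|w_3\|_{H^1}$, uniformly in $h$.

For fixed $h>0$, this product also has a compactness property: it converges strongly in $H^{-1}$ if the $w_i$ converge weakly in $H^1$ with $[w_i]$ bounded. Indeed, the convergence is locally uniform. The region $\xi<-n$ contributes $O(e^{-2hn})$. The region $\xi>n$ contributes little by \eqref{tri}, because
\[
\sum_{I\subset(n,\infty)}\|w_3\|_{L^\infty(I)}^2\ls\|w_3\|_{L^2(n,\infty)}\|w_3\|_{H^1}\le C(h)e^{-hn}[w_3]\|w_3\|_{H^1}.
\]

\begin{proof}[Proof of Proposition \ref{propring}]
Let $\{\cdot\}_k$ denote the coefficient of $a^k$. We have to solve
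\begin{equation}\label{hier}
T_{h,hc_h,k\mu_h+i\omega_h}w_k=\{e^{2h\xi}f(w(a))\}_k,\qquad k\ge0 .
\end{equation}
We use twice a consequence of the Leray-Schauder degree. Suppose that compact perturbations of the identity converge uniformly near a nondegenerate zero of their $C^1$ limit. Then they have zeros which converge to that zero. In Steps 1 and 2, continuity and compactness come from Lemma \ref{free}(a) and the compactness property above.

\emph{Step 1: $k=0$.} The unknowns are $(F,\omega',c')\in H^{-1}\times\R\times(c_*/2,2c_*)$. We put
\[
c_h=c',\qquad\omega_h=\omega+h\omega',\qquad\phi=S_{h,hc',i\omega_h}F,\qquad w_0=Q+h\phi,
\]
and we impose $\la\phi,iQ\ra=\la\phi,Q'\ra=0$. Using $\Fc(Q)=0$ and dividing by $h$, we write \eqref{hier} as
\[
F-e^{2h\xi}f'(Q)\phi+\frac{e^{2h\xi}-1}h\,d(Q''-Q)+e^{2h\xi}\big(i\omega'Q+c'(Q'+hQ)\big)=\mathcal R,
\]
where $\mathcal R=hge^{2h\xi}(2Q|\phi|^2+\bar Q\phi^2)+h^2e^{2h\xi}f(\phi)$. On bounded sets, \eqref{freeest} gives $\|\phi\|_{H^1}\ls1$ and $[\phi]\ls h^{-1/2}$. So $\|\mathcal R\|_{H^{-1}}\ls h$, by \eqref{tri} and the decay of $Q$. By Lemma \ref{free}(b), the system converges uniformly on bounded sets to
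\[
-L\phi+2d\xi(Q''-Q)+i\omega'Q+c'Q'=0,\qquad\la\phi,iQ\ra=\la\phi,Q'\ra=0,
\]
with $\phi=S_{0,0,i\omega}F$. This affine system is invertible by Proposition \ref{pulse}(i). By (iii), its solution has $c'=c_*$. We obtain $w_0,c_h,\omega_h$, with $c_h\to c_*$, $\omega_h\to\omega$, $w_0\to Q$ in $H^1$ and $\|e^{h\xi}w_0-Q\|_\ul\to0$.

Write $S_\lambda=S_{h,hc_h,\lambda+i\omega_h}$ and $V_h=e^{2h\xi}f'(w_0)$. By \eqref{tri} and Lemma \ref{free}(b),
\begin{equation}\label{normconv}
\mathrm{Id}-V_hS_\lambda\to(\lambda-L)S_{0,0,\lambda+i\omega}
\end{equation}
in operator norm on $H^{-1}$, locally uniformly in $\lambda\ge0$.

\emph{Step 2: $k=1$.} Let $F_1=T_{0,0,\mu_*+i\omega}w_1^*$. We solve $F-V_hS_\lambda F=0$ for $(F,\lambda)$, with $F-F_1$ orthogonal to $F_1$ in $H^{-1}$. By \eqref{normconv}, the limit system has the zero $(F_1,\mu_*)$. This zero is nondegenerate because $\mu_*$ is algebraically simple. We obtain $\lambda=\mu_h\to\mu_*$ and $w_1=S_{\mu_h}F$. By Lemma \ref{free}(c), we have for $k=1$
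\begin{equation}\label{convk}
\|w_k-w_k^*\|_{H^1}+\|e^{h\xi}w_k-w_k^*\|_\ul\to0 .
\end{equation}

\emph{Step 3: $2\le k\le n$, with $n$ fixed.} With $w_k=S_{k\mu_h}F$, equation \eqref{hier} says that $F-V_hS_{k\mu_h}F$ is a cubic expression in $w_0,\dots,w_{k-1}$. By induction and \eqref{tri}, this expression converges in $H^{-1}$. The limit in \eqref{normconv} is invertible for $\lambda=k\mu_*$. So $w_k$ exists for small $h$, and \eqref{convk} follows from Lemma \ref{free}(c).

\emph{Step 4: $k>n$.} For a series $Y=\sum a^kY_k$, let $|Y|_1=\sum a_0^k\|Y_k\|_{H^1}$ and $|Y|_2=\sum a_0^k[Y_k]$. If $h\le h(n)$, both norms of $w^{(n)}=\sum_{k\le n}a^kw_k$ are bounded by a constant $B$ independent of $n$. We look for a fixed point of
\[
Y\mapsto\sum_{k>n}a^kS_{k\mu_h}\{e^{2h\xi}f(w^{(n)}+Y)\}_k
\]
among the series $Y=\sum_{k>n}a^kY_k$ with $|Y|_1\le B'$ and $|Y|_2\le B'n^{-1/2}$. This set is complete for $|\cdot|_2$.

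In \eqref{tri}, we put the $H^1$ norm on a factor $w^{(n)}$ whenever there is one. This gives
\[
\sum_k a_0^k\|\{e^{2h\xi}f(w^{(n)}+Y)\}_k\|_{H^{-1}}\ls B(B+|Y|_2)^2+|Y|_2^2|Y|_1\le B(B+1)^2+1
\]
if $n$ is large in terms of $B'$. By \eqref{freeest}, $\|S_{k\mu_h}F\|_{H^1}+k^{1/2}[S_{k\mu_h}F]\ls\|F\|_{H^{-1}}$. So the set is invariant for a suitable $B'=B'(B)$ and all large $n$. For differences, we put a bracket $[\cdot]$ on the difference, and we find the Lipschitz constant $C(B+B')^2n^{-1/2}$ for $|\cdot|_2$. So there is a fixed point $Y$, and $w=w^{(n)}+Y$ solves \eqref{hier}. By \eqref{convk},
\[
\limsup_{h\to0}\|e^{h\xi}w(a_0)-w^*(a_0)\|_\ul\le B'n^{-1/2}+\sum_{k>n}a_0^k\|w_k^*\|_{L^2}.
\]
We conclude by letting $n=n(h)$ tend to infinity slowly.
\end{proof}

\section{Existence of the blow-up solution}\label{secU}

We use the notation of Section \ref{secweights}, and we write $E(U)=\pa_tU-d\Delta U-f(U)$.

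\subsection{Proof of the existence assuming technical results}

\begin{prop}[Approximate solution]\label{approx}
For $t_0$ close to $0$, there is a smooth function $U$ on $\R^N\times[t_0,0)$, supported in $|X|\le\frac12$, such that:

(i) $|U|\le C_P/\ell_0$ and $|E(U)|\ls\rho\,W/\ell_0^2$;

(ii) $|U-A|\ls\rho|t|^{-1/2}$ where $|t|\ge r^{2J}$;

(iii) $U=\chi(4|X|)\,\chi(|x|/|z|)\,P^\sharp$ where $|t|\le r^{2J}/2$, with $P^\sharp$ given by \eqref{Psharp}.
\end{prop}

\begin{prop}[Linear theory]\label{linear}
For $t_0$ close to $0$, there is a linear map $\Gc$ with the following property. If $F$ is continuous on $\R^N\times[t_0,0)$ and $|F|\le W/\ell^2$, then $v=\Gc F$ is continuous, and
\[
(\pa_t-d\Delta-f'(U))v=F,\qquad|v|\le CW,\qquad v(\cdot,t_0)\in C_c^\infty(\R^N).
\]
\end{prop}

These two statements give the following.

\begin{prop}[An exact solution close to $U$]\label{exact}
For $t_0$ close to $0$, equation \eqref{eq} has a solution $u$ on $\R^N\times[t_0,0)$ with $u(\cdot,t_0)\in C_c^\infty$ and $|u-U|\le W$.
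\end{prop}

\begin{proof}
We look for $u=U+v$, with
\[
v=\Gc\big(-E(U)+\mathcal N(v)\big),\qquad\mathcal N(v)=f(U+v)-f(U)-f'(U)v .
\]
We work in the unit ball of the space of continuous functions normed by $\|v\|=\sup|v|/W$. By Proposition \ref{approx}(i) and \eqref{small}, $|E(U)|\le o(1)W/\ell^2$. In this ball, \eqref{Wsmall} gives
\[
|\mathcal N(v)-\mathcal N(\tilde v)|\ls(\ell^{-1}+W)\,W^2\,\|v-\tilde v\|\le o(1)\,\|v-\tilde v\|\,W/\ell^2 .
\]
So the contraction mapping theorem applies.
\end{proof}

\subsection{Proof of Proposition \ref{approx}}

Let $\zeta=|z|^2$. The functions below are defined for $t_*\le t<0$, where $t_*\geq-1$ may be moved towards $0$ finitely many times. For $e_1,e_2\ge0$, let $\Sc(e_1,e_2)$ be the set of smooth functions $F(x,t)$ such that
\[
|\pa_t^i\nabla_x^nF|\le C_{i,n}|t|^{-e_1-i-\frac n2}(|t|+|x|^2)^{e_2}\qquad\mbox{for all }i,n.
\]
To a product $\zeta^aF$, with $a\in\mathbb N$ and $F\in\Sc(e_1,e_2)$, we give the \emph{order} $a+e_2-Je_1$. Let $\Kc(\nu)$ be the set of finite sums of such products of order strictly larger than $\nu$. Orders add under multiplication. In the early region, an element of $\Kc(\nu)$ is $O(\rho^{2\nu})$; each space derivative costs at most $|t|^{-1/2}$, and each time derivative at most $|t|^{-1}$.

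\begin{lemma}\label{solve}
If $F\in|t|^{-3/2}\Kc(\nu)$, there is $v\in|t|^{-1/2}\Kc(\nu)$ with $(\pa_t-d\Delta-f'(A))v=F$.
\end{lemma}

\begin{proof}
We may assume that $F=\zeta^aF_0$ with $|t|^{3/2}F_0\in\Sc(e_1,e_2)$, and we argue by induction on $a$. Let $\eta>0$ be small. We apply Lemma \ref{dich} in dimension $2$, with the exponents $e_2'=e_2+\eta$ and an admissible $e_1'\in(e_1+\eta,e_1+2\eta)$. It gives $v_0$ with $(\pa_t-d\Delta_x-f'(A))v_0=F_0$. By \eqref{Pcal} and interior regularity at the scale $|t|^{1/2}$, we have $|t|^{1/2}v_0\in\Sc(e_1',e_2')$. For small $\eta$, $\zeta^av_0$ belongs to $|t|^{-1/2}\Kc(\nu)$.

The function $\zeta^av_0$ solves the equation up to the term $d(\Delta_z\zeta^a)v_0$. This term vanishes if $a=0$. Otherwise it lies in $|t|^{-3/2}\zeta^{a-1}\Sc(e_1',e_2'+1)$, which has the same order and a smaller power of $\zeta$.
\end{proof}

\emph{Step 1: the early region.} Here $P^\sharp=\Pc(x,t+\zeta^j,\zeta^k)$. Fix an integer $n\ge M+J$ and consider the Taylor polynomial
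\[
U^0=\sum_{i+l\le n}\frac1{i!}\,\zeta^{ji+kl}\,\pa_t^i\Psi_l .
\]
By \eqref{Pcal}, $|t|^{1/2}\pa_t^i\Psi_l\in\Sc(i+l\mu,0)$. So $|t|^{1/2}$ times the term of index $(i,l)$ has order $i+l\mu(q-J)\ge i+l$. In particular, $U^0-A\in|t|^{-1/2}\Kc(\frac12)$.

The function $\Pc(x,t+s,b)$ solves the equation in the plane for all small $(s,b)$. Hence $(\pa_t-d\Delta_x)U^0-f(U^0)$ contains only terms of total degree larger than $n$ in $(\zeta^j,\zeta^k)$, and it belongs to $|t|^{-3/2}\Kc(n)$. If $(i,l)\ne(0,0)$, then $i+l\mu\ge1$. So $\Delta_z$ maps the term of index $(i,l)$ into $|t|^{-3/2}\zeta^{ji+kl-1}\Sc(i+l\mu-1,0)$, where the order is at least $i+l-1+J\ge J$. Therefore
\[
E(U^0)\in|t|^{-3/2}\Kc(J-\tfrac12).
\]
Suppose that $\tilde U-A\in|t|^{-1/2}\Kc(\frac12)$ and $E(\tilde U)\in|t|^{-3/2}\Kc(\nu)$, with $\nu\ge\frac12$. Let $v$ be given by Lemma \ref{solve} for $F=-E(\tilde U)$. Then
\[
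E(\tilde U+v)=-\big(f(\tilde U+v)-f(\tilde U)-f'(A)v\big)\in|t|^{-3/2}\Kc(\nu+\tfrac12).
\]
Starting from $U^0$, after finitely many steps we obtain $U^e$ with
\begin{equation}\label{Ue}
E(U^e)\in|t|^{-3/2}\Kc(n),\qquad U^e-U^0\in|t|^{-1/2}\Kc(J-\tfrac12).
\end{equation}
Write $|D|_*=|D|+|t|^{1/2}|\nabla D|+|t|(|\pa_tD|+|\Delta D|)$. In the early region, $\zeta^j/|t|$ and $\zeta^k|t|^{-\mu}$ are $O(\rho^2)$, and their first two derivatives in $z$ are bounded. By \eqref{Pcal}, Taylor's formula and \eqref{Ue}, we have there
\begin{equation}\label{match}
|U^e-P^\sharp|_*\ls|t|^{-1/2}\rho^{2J-1}\ls1,\qquad|\nabla_zP^\sharp|+|\Delta_zP^\sharp|\ls|t|^{-1/2}.
\end{equation}

\emph{Step 2: the late region.} Here we use $U^{\rm late}=\chi(4|X|)\chi(|x|/|z|)P^\sharp$. Let $\ell_1=|z|^q+|x|+|\sigma|^{1/2}$. For $|X|\le\frac12$ we have $r^q\le|z|^q+|x|$, so $\ell_0\le\ell_1$. Hence \eqref{Pbound} gives $|U^{\rm late}|\le C_{0,0}/\ell_0$.

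On the support of $U^{\rm late}$ we have $|z|\approx r$. By \eqref{Plambda} and \eqref{Pbound}, the operator $\lambda\pa_\lambda$ preserves the bounds on $P_\lambda$. So
\[
|\nabla_zP^\sharp|\ls\frac1{r\ell_1}+\frac{r^{2j-1}}{\ell_1^3},\qquad
|\Delta_zP^\sharp|\ls\frac1{r^2\ell_1}+\frac{r^{2j-2}}{\ell_1^3}+\frac{r^{4j-2}}{\ell_1^5}.
\]
Since $E(P^\sharp)=-d\Delta_zP^\sharp$ and $r^q\le\ell_0\ls r^J$, we get from \eqref{param}
\[
\ell_0^2|E(P^\sharp)|\ls r^{J-2}+r^{2j-2-q}+r^{4j-2-3q}\ls1 .
\]
At points of the support where one of the two cut-offs differs from $1$, we have $\ell_1\gtrsim r$. So the cut-offs add an error $O(r^{-3})$, and $\ell_0^2|E(U^{\rm late})|\ls1$.

\emph{Step 3: matching.} With $\chi_e=\chi(|X|^{2J}/|t|)$, we define
\[
U=\chi_eU^e+(1-\chi_e)U^{\rm late}.
\]
This function is smooth, and (ii) and (iii) hold. In the early region, $|U^e|\le(C_{0,0}+o(1))|t|^{-1/2}$. So $|U|\le C_P/\ell_0$ everywhere.

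In the overlap $r^{2J}/2\le|t|\le r^{2J}$, we have
\[
D:=U^e-U^{\rm late}=(U^e-P^\sharp)+\big(1-\chi(|x|/|z|)\big)P^\sharp .
\]
The last term is supported where $|x|\approx r$. We bound it and its derivatives in $(x,t)$ by \eqref{Pbound}, and its derivatives in $z$ by \eqref{match}. This gives $|D|_*\ls1/r$. Since $U=U^{\rm late}+\chi_eD$, we get $E(U)=E(U^{\rm late})+O(|t|^{-1}r^{-1})$ in the overlap.

Thus $\ell_0^2|E(U)|\ls1/r$ in the whole late region, and $1/r\ls\rho W$ by \eqref{Wlate}. Elsewhere $U=U^e$, and $\ell_0^2|E(U)|\ls|t|^{-1/2}\rho^{2n}\ls\rho W$ by \eqref{Ue} and \eqref{Wearly}. This proves Proposition \ref{approx}. \qed

\subsection{Proof of Proposition \ref{linear}}

Let $Y=X/|t|^{1/2}$. We first solve the equation forward in time, with an artificial damping $b=B_0\,\chi(|Y|/R_0)/|t|$. Then we remove the damping by means of Lemma \ref{dich}.

\begin{lemma}[The damped problem]\label{outer}
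If $\Lambda$ is large in terms of $\e,\kappa,N,C_P$, there are $B_0$ and $R_0$ such that the following holds for $t_0$ close to $0$. If $F$ is continuous and $|F|\le W/\ell^2$, the solution of
\[
(\pa_t-d\Delta-f'(U)+b)v=F,\qquad v(\cdot,t_0)=0,
\]
satisfies $|v|\le CW$.
\end{lemma}

\begin{proof}
\emph{Step 1: the weight.} We have $|\nabla\ell_0^2|\ls r^{2j-1}\le\rho\,\ell_0$. By \eqref{small}, it follows that $|\nabla\ell|=o(1)$ and $|\nabla\ell_0^2|/\ell_0^2=o(1)/\ell$. Also $|\pa_t\ell^2|\le1$, and $r\approx\rho$ where $\sigma\le0$. Therefore
\[
|\nabla\log W|\le\frac C\rho+\frac{o(1)}\ell,\qquad\pa_t\log W=\frac\Lambda{\ell^2}-\frac M{2\rho^2}.
\]
Next, $\ell^2\le|t|+\min(2r^{2j},|t_0|)$, so $\ell^2/\rho^2\le|t|/\rho^2+o(1)$. Hence $\rho^{-2}\le(R_0^{-2}+o(1))\ell^{-2}$ where $|Y|\ge R_0$. Where $|Y|\le R_0$, we have $\rho^{-2}\le b/B_0$. Taking $R_0$ and $B_0$ large, we obtain
\begin{equation}\label{super}
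\pa_t\log W+b-\frac{2|d|^2}\e|\nabla\log W|^2\ge\frac{\Lambda-1}{\ell^2}.
\end{equation}
For a point $Z=(X,t)$, let $\mathcal Q(Z)$ and $\mathcal Q'(Z)$ be the backward cylinders at $Z$ of radii $\ell(Z)/4$ and $\ell(Z)/8$. On $\mathcal Q(Z)$, the ratio $\ell/\ell(Z)$ lies in $[\frac12,2]$, and $W\approx W(Z)$.

\emph{Step 2: local energy.} Extend $v$ and $F$ by $0$ for $t<t_0$. Fix $t'<0$. Let $H$ be the supremum of the mean value of $|v/W|^2$ on $\mathcal Q'(Z)$, over all $Z$ with $t_0\le t\le t'$. It is finite, since $v$ and $1/W$ are bounded up to time $t'$.

Let $\phi$ be a standard cut-off, equal to $1$ on $\mathcal Q'(Z)$ and to $0$ on the parabolic boundary of $\mathcal Q(Z)$. We multiply the equation by $\bar v\phi^2W^{-2}$, take the real part and integrate. The cross terms are handled by
\[
2|d||v||\nabla v|\phi\big(|\nabla\phi|+\phi|\nabla\log W|\big)\le\e\phi^2|\nabla v|^2+\frac{2|d|^2}\e|v|^2\big(|\nabla\phi|^2+\phi^2|\nabla\log W|^2\big).
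\]
Using \eqref{super} and $|f'(U)|\le3|g|C_P^2\ell^{-2}$, we find
\[
\big(\Lambda-2-3|g|C_P^2\big)\iint_{\mathcal Q'(Z)}\Big|\frac vW\Big|^2\le C(\e,N)\iint_{\mathcal Q(Z)}\Big(1+\Big|\frac vW\Big|^2\Big).
\]
The cylinder $\mathcal Q(Z)$ is covered by $C(N)$ cylinders $\mathcal Q'(Z')$ with $Z'\in\mathcal Q(Z)$. So
\[
(\Lambda-2-3|g|C_P^2)H\le C(\e,N)(1+H),
\]
and $H\le1$ if $\Lambda$ is large as stated.

Finally, $\ell^2(b+|f'(U)|)\le C$. So interior regularity on $\mathcal Q'(Z)$ turns the bound $H\le1$ into $|v(Z)|\le CW(Z)$. The constant does not depend on $t'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Let $|F|\le W/\ell^2$, and let $v_1$ be given by Lemma \ref{outer}. Take $R\ge2R_0$. If $t_0$ is close to $0$ in terms of $R$, then on $|Y|\le2R$ we have
\begin{equation}\label{cone}
\ell^2\approx|t|,\qquad W\approx|t|^{\frac M2-\Lambda}\la Y\ra^M,
\end{equation}
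with constants independent of $R$, where $\la Y\ra=(1+|Y|^2)^{1/2}$.

The function $bv_1$, extended by $0$ to $-1\le t\le t_0$, is continuous. It is supported in $|Y|\le2R_0$ and bounded by $C|t|^{\frac M2-\Lambda-1}$. We apply Lemma \ref{dich} with the exponents \eqref{e12}, for which $2e_2\le M-1$. Together with interior regularity, it gives $v_2$ such that, for $t\ge t_0$,
\[
(\pa_t-d\Delta-f'(A))v_2=bv_1,\qquad|v_2|+|t|^{1/2}|\nabla v_2|\le C|t|^{\frac M2-\Lambda}\la Y\ra^{M-1}.
\]
For $t\le t_0$, $v_2$ solves the homogeneous equation, so $v_2(\cdot,t_0)$ is smooth.

Let $\chi_R=\chi(|Y|/R)$ and $\Gc_0F=v_1+\chi_Rv_2$. Then $|\Gc_0F|\le CW$ and $\Gc_0F(\cdot,t_0)\in C_c^\infty$. Moreover $(\pa_t-d\Delta-f'(U))\Gc_0F=F+\mathcal EF$, where
\[
\mathcal EF=(\pa_t\chi_R-d\Delta\chi_R)v_2-2d\nabla\chi_R\cdot\nabla v_2+\chi_R\big(f'(A)-f'(U)\big)v_2 .
\]
The first two terms are supported in $R\le|Y|\le2R$. By \eqref{cone} and Proposition \ref{approx}(ii),
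\[
|\mathcal EF|\le\big(CR^{-1}+o(1)\big)W/\ell^2 .
\]
We fix $R$ large and then $t_0$ close to $0$, so that $\mathcal E$ has norm at most $\frac12$ for the norm $\sup\ell^2|F|/W$. Then $\Gc=\Gc_0(\mathrm{Id}+\mathcal E)^{-1}$ has the required properties.
\end{proof}

\section{Single point blow-up, rate and profile}\label{secend}

We now prove Theorem \ref{th1}. Let $u$ be given by Proposition \ref{exact}. By Proposition \ref{approx}(i) and \eqref{Wsmall},
\begin{equation}\label{final}
|u|\ls1/\ell_0,\qquad|u-U|\ls\rho/\ell_0 .
\end{equation}
Either $|\sigma|\ge|t|/2$ or $r^{2j}\ge|t|/2$. In both cases $\ell_0\gtrsim|t|^\alpha$. So $u$ is bounded on $\R^N\times[t_0,t']$ for each $t'<0$, and it is the $L^\infty$ solution with data $u(\cdot,t_0)$. Since $\ell_0\ge r^q$, $u$ stays bounded up to $t=0$ outside any neighborhood of the origin. Treating separately $r\le\eta$ and $r\ge\eta$, with $\eta$ arbitrarily small, we also get from \eqref{final}
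\begin{equation}\label{negl}
|t|^\alpha\|u(t)-U(t)\|_{L^\infty}\to0\qquad\mbox{as }t\to0 .
\end{equation}

Let $(y,\tau)$ stay in a compact set, and take $x=|t|^\alpha y$ and $|z|^{2j}=|t|+\tau|t|^{2\alpha}$. For $t$ close to $0$, we have $|x|\le|z|$ and $|t|\le r^{2J}/2$. So $U=P^\sharp$ at this point, by Proposition \ref{approx}(iii). Moreover, $\lambda=|z|^q$ satisfies $\lambda|t|^{-\alpha}\to1$ and $(t+|z|^{2j})/\lambda^2\to\tau$. By \eqref{Plambda}, \eqref{Psharp} and \eqref{negl},
\[
|t|^{\alpha(1+2i\varpi)}u(|t|^\alpha y,z,t)\to P(y,\tau).
\]
This is (ii). It implies that $\liminf_{t\to0}|t|^\alpha\|u(t)\|_{L^\infty}\ge\|P\|_{L^\infty}>0$. In particular, $u$ blows up at $t=0$, at the origin.

For the reverse inequality, recall that $|U|\ls|t|^{-1/2}$ in the early region. Elsewhere on the support of $U$,
\[
|U|\le|P^\sharp|\le\min\big(|z|^{-q}\|P\|_{L^\infty},\,C|\sigma|^{-1/2}\big).
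\]
Given $\eta\in(0,1)$, we use the first bound where $|z|^{2j}\ge(1-\eta)|t|$, and the second one otherwise. This gives $\limsup_{t\to0}|t|^\alpha\|U(t)\|_{L^\infty}\le(1-\eta)^{-\alpha}\|P\|_{L^\infty}$. With \eqref{negl}, this proves (i).

It remains to translate time, so that $T=|t_0|$, and to undo the normalization \eqref{eq}. The latter produces the factor $\beta^{-j}$ in (ii). Theorem \ref{th1} is proved. \qed

\appendix

\section{Properties of the pulse}\label{apppulse}

We prove Proposition \ref{pulse}. Here $\e$ is small, $\frac25\le\kappa\le\frac12$, and all constants are uniform in $(\e,\kappa)$. For related spectral computations near the Schr\"odinger limit, see Kapitula and Sandstede \cite{KS}.

\emph{Step 1: the explicit solution} (\cite{HS,PeS}). Let $\nu=1+i\gamma$. The function $Q=B\sech^{\nu}(\eta_\e\xi)$ is a zero of $\Fc$ when
\[
d(\eta_\e^2\nu^2-1)=i\omega\qquad\mbox{and}\qquad d\,\eta_\e^2\,\nu(\nu+1)=gB^2 .
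\]
These equations determine real $\omega$ and $B>0$ if $\gamma$ is the small root of the first equation below, and $\eta_\e$ is given by the second:
\[
\frac{3\gamma}{2-\gamma^2}=\frac{\e(1-\kappa)}{1+\kappa\e^2},\qquad\eta_\e^{-2}=1-\gamma^2-\frac{2\gamma}\e .
\]
Then $\gamma=\frac23(1-\kappa)\e+O(\e^3)$. Hence $\omega=\eta^2-1+O(\e)$ and $Q=Q_0+O(\e)$ in the Schwartz class, where
\[
Q_0=\sqrt2\,\eta\sech(\eta\xi),\qquad\eta^2=\frac3{4\kappa-1}.
\]
We have $\|Q_0\|_{L^2}^2=4\eta$, $\|Q_0'\|_{L^2}^2=\frac43\eta^3$ and $\|Q_0\|_{L^4}^4=\frac{16}3\eta^3$.

\emph{Step 2: the real spectrum.} As operators from $H^1$ to $H^{-1}$, we have $L=L^0+O(\e)$, where
\[
L^0v=i(v''-\eta^2v+2Q_0^2v+Q_0^2\bar v)
\]
is the linearization of the cubic Schr\"odinger equation at its soliton. We use a classical fact (see Weinstein \cite{W}): the only real point of the spectrum of $L^0$ is $0$, and it is an isolated eigenvalue whose generalized eigenspace is spanned by $iQ_0$, $\pa_\eta Q_0$, $Q_0'$ and $i\xi Q_0$. One has $L^0\pa_\eta Q_0=2i\eta Q_0$ and $L^0(i\xi Q_0)=-2Q_0'$. By Fourier transform and a Neumann series, $(\lambda-L^0)^{-1}:H^{-1}\to H^1$ stays bounded as $\lambda\to+\infty$.

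Let $\Pi$ be the Riesz projection of $L$ for a small fixed circle around $0$. It has rank $4$, and it is $O(\e)$ close to that of $L^0$. Moreover,
\begin{equation}\label{res}
\|(\lambda-L)^{-1}(1-\Pi)\|_{H^{-1}\to H^1}\le C\qquad\mbox{for all }\lambda\ge0 .
\end{equation}
The range of $\Pi$ is spanned by $iQ,Q'\in\ker L$, together with $\phi_+=\Pi\,\pa_\eta Q_0$ and $\phi_-=\Pi(i\xi Q_0)$. By parity,
\[
L\phi_+=\mu_*\phi_++\theta_+iQ,\qquad L\phi_-=\mu_-\phi_-+\theta_-Q',
\]
with real coefficients, $\theta_+=O(1)$ and $\theta_-=-2+O(\e)$.

We compute $\mu_*$ and $\mu_-$ from the balance of mass and momentum:
\[
\la\Fc(w),w\ra=\e G(w),\qquad\la\Fc(w),iw'\ra=\e H(w),
\]
where $G(w)=\kappa\|w\|_{L^4}^4-\|w\|_{H^1}^2$ and $H(w)=\la w''-w+\kappa|w|^2w,iw'\ra$. Differentiating at $Q$, we get
\begin{equation}\label{mus}
\mu_*\la\phi_+,Q\ra=\e G'(Q)\phi_+,\qquad\mu_-\la\phi_-,iQ'\ra=\e H'(Q)\phi_- .
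\end{equation}
As a function of $\eta$, $G(Q_0)=4\eta\big(\frac{4\kappa-1}3\eta^2-1\big)$. At our value of $\eta$ it vanishes, with derivative $8$. Next,
\[
H(e^{is\xi}Q_0)=s\big(2\|Q_0'\|_{L^2}^2-G(Q_0)\big)+O(s^3).
\]
Finally $\la\pa_\eta Q_0,Q_0\ra=2$ and $\la i\xi Q_0,iQ_0'\ra=-2\eta$. Therefore
\[
\mu_*=4\e+O(\e^2),\qquad\mu_-=-\tfrac43\eta^2\e+O(\e^2).
\]
With \eqref{res}, this proves (i) and (ii).

\emph{Step 3: the ring shrinks.} On odd functions, the kernel of the adjoint of $L^0$ is spanned by $iQ_0'$. So the kernel of the adjoint of $L$ is spanned by some $\psi=iQ_0'+O(\e)$. Pairing $L\phi_-$ with $\psi$ gives $\theta_-\la Q',\psi\ra=-\mu_-\la\phi_-,\psi\ra$. The numbers $\theta_-$, $\mu_-$ and $\la\phi_-,\psi\ra$ are negative, so $\la Q',\psi\ra>0$. On the other hand,
\[
\la d\xi(Q''-Q),\psi\ra=\tfrac12\big(\|Q_0\|_{L^2}^2-\|Q_0'\|_{L^2}^2\big)+O(\e)=-\frac{4\eta(1-2\kappa)}{4\kappa-1}+O(\e).
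\]
By \eqref{range}, this is negative if $K$ is large. So (iii) holds with $c_*=-2\la d\xi(Q''-Q),\psi\ra/\la Q',\psi\ra$.

\emph{Step 4: an unstable curve of size independent of $\e$.} We look for even functions $V=Q+\sum_{k\ge1}a^kV_k$ and a real series $\Omega=\sum_{k\ge1}a^k\Omega_k$ such that
\begin{equation}\label{inv}
\mu_*a\pa_aV+i\Omega V=\Fc(V).
\end{equation}
We take $V_1=-\phi_+$ and $\Omega_1=-\theta_+$. Let $y_k=\|V_k\|_{H^1}+|\Omega_k|$ and $y=\sum_{k\ge1}y_ka^k$. Let $s_k$ be the coefficient of $a^k$ in $y^2+y^3+y^4$; it involves only $y_1,\dots,y_{k-1}$. At order $k\ge2$, equation \eqref{inv} reads
\[
(k\mu_*-L)V_k+i\Omega_kQ=N_k,\qquad\|N_k\|_{H^1}\le Cs_k,
\]
where $N_k$ is determined by the lower orders. This has a unique solution of the form $V_k=x_k\phi_++V_k^\perp$ with $\Pi V_k^\perp=0$. By \eqref{res}, $\|V_k^\perp\|_{H^1}\le Cs_k$. The component along $iQ$ gives $|\Omega_k|\le C(|x_k|+s_k)$.

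To bound $x_k$ without losing a factor $1/\e$, we pair \eqref{inv} with $V$, which gives $\frac12\mu_*a\pa_a\|V\|_{L^2}^2=\e G(V)$. At order $k$, this says that $k\mu_*\la V_k,Q\ra-\e G'(Q)V_k=O(k\e s_k)$. By \eqref{mus} and the bound on $V_k^\perp$,
\[
(k-1)\mu_*\la\phi_+,Q\ra\,x_k=O(k\e s_k).
\]
Hence $y_k\le Cs_k$ for $k\ge2$, and $y_1\le C$. By induction on the partial sums, $y(a)\le2Ca$ for $0\le a\le a_1$, with $a_1>0$ independent of $(\e,\kappa)$. It follows that
\[
\|V(a)\|_{L^2}^2=\|Q\|_{L^2}^2-2a\la\phi_+,Q\ra+O(a^2).
\]
Since $\la\phi_+,Q\ra=2+O(\e)$, there is an absolute constant $a_0>0$ with $\|V(a_0)\|_{L^2}^2\le\|Q\|_{L^2}^2-a_0$.

As $(\e,\kappa)\to(0,\frac12)$, we have $\kappa\|Q\|_{L^2}^2\to2\sqrt3$. So $\kappa\|V(a_0)\|_{L^2}^2<2\sqrt3$ under \eqref{range}, if $K$ is large. Then (iv) holds with $w^*=e^{i\Theta}V$, where $\Theta=\sum_{k\ge1}a^k\Omega_k/(k\mu_*)$. \qed

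\section{Spectral properties of the linearization around $A$}\label{applin}

We prove Lemma \ref{dich}. In the similarity variables $Y=X/|t|^{1/2}$, $s=-\log|t|$ and $w=|t|^{\frac12+i\varpi}v$, the equation becomes
\[
\pa_sw=d\Delta w-\tfrac12Y\cdot\nabla w-(\tfrac12+i\varpi)w+f'(\Phi)w+\tilde F,\qquad|\tilde F|\le e^{\nu s}\la Y\ra^{2e_2},
\]
with $\nu=e_1-e_2$. Let $\mathbb E$ be the space of continuous $w$ such that $w/\la Y\ra^{2e_2}\to0$ at infinity, with the weighted supremum norm. Then $\tilde F$ is continuous with values in $\mathbb E$, and the homogeneous equation defines a strongly continuous semigroup $S(s)$ on $\mathbb E$.

The modulus of the kernel of $e^{td\Delta}$ is $C_d=(|d|/\e)^{n/2}$ times the kernel of $e^{tD\Delta}$, where $D=|d|^2/\e$. We set
\[
C_n=C_d\limsup_{|Y|\to\infty}|f'(\Phi)| .
\]
Since $\Phi$ tends to $0$ at infinity in $\R^2$, we have $C_2=0$. Write $f'(\Phi)=V_1+V_2$, with $V_1$ smooth and compactly supported, and $C_d\|V_2\|_{L^\infty}\le C_n+\frac12$. Let $S_2(s)$ be the semigroup obtained with $V_2$ in place of $f'(\Phi)$. Iterating Duhamel's formula, we get
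\[
|S_2(s)w|(Y)\le C_d\,e^{C_ns}\big(e^{(1-e^{-s})D\Delta}|w|\big)(e^{-s/2}Y).
\]
So, for each $s>0$ and for $R$ large in terms of $s$, the operator $(1-\chi(|Y|/R))S_2(s)$ has norm at most $2C_de^{(C_n-e_2)s}$. By interior regularity, $\chi(|Y|/R)S_2(s)$ and $V_1S_2(s)$ are compact and norm continuous for $s>0$. By Duhamel's formula, $S(s)-S_2(s)$ is compact too. Letting $s\to\infty$, we see that the essential spectral radius of $S(1)$ is at most $e^{C_n-e_2}<e^\nu$.

Outside this radius, the spectrum of $S(1)$ consists of isolated eigenvalues of finite multiplicity. Except for countably many $e_1$, none of them has modulus $e^\nu$. Let $\Pi$ be the finite rank spectral projection for those of modulus larger than $e^\nu$. Then, for some $\eta>0$ and all $s\ge0$,
\[
\|S(s)(1-\Pi)\|\le Ce^{(\nu-\eta)s},\qquad\|S(-s)\Pi\|\le Ce^{-(\nu+\eta)s}.
\]
With $s_*=-\log|t_*|$, the formula
\[
w(s)=\int_{s_*}^sS(s-s')(1-\Pi)\tilde F(s')\,ds'-\int_s^\infty S(s-s')\Pi\tilde F(s')\,ds'
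\]
defines a solution with $\|w(s)\|_{\mathbb E}\le Ce^{\nu s}$. This is the required bound. \qed

\end{document}
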